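\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,breaklinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hhat}{{\widehat h}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GCD}{GCD}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{An Ailon--Rudnick theorem for semiabelian schemes over a curve}
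\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve over an algebraically closed field of characteristic $0$, and let $P_i,Q_i$ ($1\le i\le n$) be sections of semiabelian schemes over $C$. Suppose that at infinitely many points of $C$ every $Q_i$ specializes to a multiple of $P_i$. We show that some $Q_i$ is a multiple of $P_i$, or $(P_1,\dots,P_n)$ lies in a subgroup of dimension at most one, or it is a Ribet section. Ghioca, Hsia and Tucker proved this for two elliptic surfaces over $\Qbar$. We also settle their question on a relative Mordell--Lang theorem for semiabelian schemes. Finally, we find all exceptions to Pink's conjecture for curves in semiabelian schemes, leaving aside only the subgroups created by extra endomorphisms of the abelian quotient.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Ailon and Rudnick \cite{AR} proved that $\gcd(a^n-1,b^n-1)$ divides a fixed nonzero polynomial whenever $a,b\in\C[x]$ are nonconstant and multiplicatively independent. Ghioca, Hsia and Tucker \cite{GHT} found an elliptic counterpart. They consider sections $P_i,Q_i$ ($i=1,2$) of two elliptic surfaces over a curve defined over $\Qbar$. If there are infinitely many parameters at which each $Q_i$ becomes a multiple of $P_i$, then $P_1$ and $P_2$ are related by isogenies, or some $Q_i$ is a multiple of $P_i$. They left open the case of other ground fields, and they asked what happens for semiabelian schemes. Here we treat all semiabelian schemes, split or not, over any algebraically closed field of characteristic $0$.

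Let $k$ be such a field, let $C$ be a smooth projective curve over $k$, and put $K=k(C)$. A semiabelian variety $G$ over $K$ is an extension of an abelian variety by a torus. It spreads out over a dense open subset of $C$, so a point $R\in G(K)$ has a specialization $R_t\in G_t(k)$ for all but finitely many $t\in C(k)$. Subgroups, homomorphisms and characters are always understood over $\Kbar$. We say that $R$ \emph{generates} $G$ if $\Z R$ is Zariski dense in $G$.

Non-split groups have sections with unexpectedly many torsion values. Let $A$ be an abelian variety and let $\cP_A$ be the Poincar\'e bundle on $A\times A^\vee$. For $q\in A^\vee$, the nonzero vectors of $\cP_A|_{A\times\{q\}}$ form an extension $G_q$ of $A$ by $\Gm$. For any homomorphism $f:A\lra A^\vee$, the bundle $\cP_A$ is canonically trivial on the graph of $f-f^\vee$. Hence every point $p$ of $A$ has a distinguished lift
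\[
r_f(p)\in G_q,\qquad q=(f-f^\vee)(p).
\]
If $p$ has order $m$, then the order of $r_f(p)$ divides $m^2$; see \cite{JR} and \cite[\S3]{BE}.

We call $R\in G(K)$ a \emph{Ribet section} if a nonzero multiple of $R$ is the image of $r_f(p)$ under a homomorphism $G_q\lra G$ with finite kernel, where $p$ is a nontorsion point of an elliptic curve over $\Kbar$ and $f\ne f^\vee$. The elliptic curve then has complex multiplication, and $G$ is not isogenous to a split group. We call $R$ \emph{special} if it is a Ribet section or lies in an algebraic subgroup of dimension at most $1$.

Our main result is as follows.

\begin{thm}
\label{main}
Let $G_1,\dots,G_n$ be semiabelian varieties over $K$ and let $P_i,Q_i\in G_i(K)$. Suppose that for each $t$ in an infinite set $\Sigma\subset C(k)$ there are integers $m_{i,t}$ such that $[m_{i,t}](P_i)_t=(Q_i)_t$ for $i=1,\dots,n$. Then at least one of the following holds:
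\begin{enumerate}
\item[(i)] the point $(P_1,\dots,P_n)$ of $G_1\times\dots\times G_n$ is special;
\item[(ii)] for all but finitely many $t\in\Sigma$, there is an $i$ with $[m_{i,t}]P_i=Q_i$.
\end{enumerate}
\end{thm}

For $k=\Qbar$ and two elliptic curves, this gives \cite[Theorem~1.1]{GHT}. Ribet sections cannot be left out of (i). Indeed, take $n=1$, $Q_1=r_f(p)$ and $P_1=2Q_1$, with $p$ nonconstant. Then $(Q_1)_t$ is a multiple of $(P_1)_t$ whenever $p_t$ has odd order.

The next theorem answers the question in \cite[\S1]{GHT} about a relative Mordell--Lang theorem for semiabelian schemes.

\begin{thm}
\label{thm:ML}
Let $G$ be a semiabelian variety over $K$ and let $\Gamma\subset G(K)$ be a finitely generated subgroup. For all but finitely many $t\in C(k)$, every $R\in\Gamma$ such that $R_t$ is torsion is special.

In particular, let $Q\in G(K)$, and suppose that $Q_t$ lies in the division group of $\Gamma_t$ for infinitely many $t$. Then $MQ-\gamma$ is special for some $M\ge1$ and some $\gamma\in\Gamma$.
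\end{thm}

Both theorems belong to the circle of Pink's conjecture \cite[Conjecture~6.1]{Pink}. For a point $P$ generating $G$, it predicts that $P_t$ lies in a subgroup of $G_t$ of codimension at least $2$ for only finitely many $t$. Bertrand observed that Ribet sections are counterexamples (see \cite{BE}). To describe the counterexamples in general, let $T$ be the toric part of $G$ and put $A=G/T$. A character $\chi$ of $T$ pushes $G$ out to an extension $G_{q_\chi}$ of $A$ by $\Gm$, and we write $P_\chi$ for the image of $P$ there.

Call an algebraic subgroup $H\subset G_t$ \emph{admissible} if the identity component of its image in $A_t$ is the specialization of an abelian subvariety of $A$. All fibers of flat subgroup schemes are admissible. So are the subgroups which appear because the extension class degenerates at $t$. If $\End(A_t)$ has the same rank as $\End(A)$, every subgroup of $G_t$ is admissible.

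\begin{thm}
\label{thm:Pink}
Let $P\in G(K)$ generate the semiabelian variety $G$, and let $p$ be its image in $A$. The following are equivalent:
\begin{enumerate}
\item[(i)] for infinitely many $t\in C(k)$, the point $P_t$ lies in an admissible subgroup of $G_t$ of codimension at least $2$;
\item[(ii)] there are an elliptic curve $E=E^\vee$, homomorphisms $\phi,\psi:A\lra E$ and a nontrivial character $\chi$ of $T$ such that $\phi(p)$ is nonconstant and $P_\chi=r_f(p)$, where $f=\phi^\vee\psi$.
\end{enumerate}
If $A$ is isotrivial, or is isogenous to a power of an elliptic curve, the word ``admissible'' can be omitted.
\end{thm}

Condition (ii) does not require complex multiplication. It holds for $A=E^2$, $p=(x,y)$, $q=(y,-x)$ and the corresponding point $r_f(p)\in G_q$, for any $E$ and any independent nonconstant points $x,y$.

Over $\Qbar$, Barroero and Capuano \cite{BC20} proved Theorem~\ref{thm:Pink} for abelian schemes, building on \cite{HP,BC17}; we use their result. They also obtained a statement of Mordell--Lang type and a new proof of the theorem of \cite{GHT}. Barroero, K\"uhne and Schmidt \cite{BKS} treated constant semiabelian varieties. The closest earlier work is that of Barroero, Capuano and Turchet \cite{BCT}. They extended \cite{GHT}, with a common multiplier, to \emph{split} semiabelian schemes over $\Qbar$, and they pointed to Ribet sections as the obstacle in general.

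For non-split families, torsion values on semiabelian surfaces were determined in \cite{BMPZ}, and extensions of a fixed CM elliptic curve by $\Gm$ were studied in \cite{BS}. See \cite{GuH,ND} for recent work on special subvarieties and torsion values. Over larger fields, results were available for tori \cite{BMZ}, for constant abelian varieties \cite{BD22}, for semiabelian varieties defined over $\Qbar$ and powers of the Legendre family \cite{BD}, and for torsion values on abelian schemes \cite{GaH}. To our knowledge, for $k=\C$ our results are new even for general abelian schemes. In other directions, \cite{GS} gives a converse to the theorem of \cite{GHT} on a single elliptic surface, and \cite{BCGT} treats nondegenerate subvarieties of abelian schemes over bases of any dimension.

We do not prove the full corrected form of Pink's conjecture for curves. What is missing from Theorem~\ref{thm:Pink} is the finiteness of the set of $t$ for which $p_t$ lies in a non-admissible subgroup of $A_t$. This is a case of the Zilber--Pink conjecture for the abelian scheme alone. We also prove nothing for bases of higher dimension.

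The main new point is the simultaneous occurrence of one elliptic relation and one relation in the Poincar\'e bundle. We bound the height of such parameters with Mumford's formula \cite{Mum} and Roth's theorem. The elliptic relation then makes their conjugates dense in $C(\C)$. Here we rely, as \cite{GHT} does, on DeMarco and Mavraki \cite{DM}, and we use real coefficients as in \cite{DM2}. The other relation confines the conjugates to a level set of a canonical norm, which forces that norm to be constant. Playing equidistribution against a maximal compact subgroup in this way goes back to Bilu \cite{Bilu}; see \cite{Kuhne} for semiabelian varieties. The passage from $\Qbar$ to $k$ is a geometric argument with intersection multiplicities.

Section~\ref{sec:prelim} fixes notation and recalls the results we need. Section~\ref{sec:poincare} studies relations in the Poincar\'e bundle over $\Qbar$. The three theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:gcd} gives an application to greatest common divisors.

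\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions}
We may always replace $C$ by a finite cover and discard finitely many of its points. So we assume that our tori are split and that isotrivial elliptic curves are constant. We also assume that the $3$-torsion points, the endomorphisms and the geometrically simple factors of our abelian varieties are defined over $K$.

We fix a dense open set $U\subset C$ over which the given data spread out. Over a smooth base in characteristic $0$, homomorphisms, abelian subvarieties and isomorphisms of rigidified line bundles extend uniquely from the generic fiber of an abelian scheme. Thus all of these specialize at every $t\in U(k)$.

We identify an elliptic curve $E$ with its dual. A point of $E(K)$ is \emph{constant} if it is torsion, or if $E$ is constant and the point lies in $E(k)$. A subscript $\Q$ or $\R$ denotes a tensor product.

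\subsection{Symbols}
\label{subsec:symbols}
Let $B$ be an abelian variety over $K$ and let $b\in B(K)$ generate $B$. A \emph{symbol} is an isomorphism class of pairs $\sigma=(L,s)$, where $L$ is a symmetric line bundle on $B$, rigidified at the origin, and $s$ is a nonzero vector of the fiber $L_b$. Symbols form a group $\cS(B,b)$ under tensor product. Rigidified bundles have no nontrivial automorphisms, so the symbols with $L$ trivial form the subgroup $K^*$.

A symmetric bundle whose class in $\NS(B)$ vanishes has order at most $2$. For homomorphisms $\pi:B\lra A$ and $\kappa:B\lra A^\vee$, the bundle $(\pi,\kappa)^*\cP_A$ is symmetric, with class
\begin{equation}
\label{eq:class}
\pi^\vee\kappa+\kappa^\vee\pi\in\Hom(B,B^\vee).
\end{equation}

Given a finitely generated group $X$ of symbols, we shrink $U$ so that $s$ has no zeros or poles on $U$ for all $(L,s)\in X$. Let $B'\subset B$ be an abelian subvariety. We say that $(L,s)$ is \emph{trivial at $t$ along $B'$} if $L|_{B'}$ is trivial and, for some $M\ge1$, we have $Mb_t\in B'_t$ and $s_t^{\otimes M^2}$ corresponds to $1$ under
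\[
L_{b_t}^{\otimes M^2}\cong L_{Mb_t}\cong k.
\]
These isomorphisms come from the unique rigidified isomorphisms $L^{\otimes M^2}\cong[M]^*L$ and $L|_{B'}\cong\mathcal O_{B'}$.

\subsection{The symbols of a section}
\label{subsec:sections}
Let $G$ be an extension of $A$ by a torus with character group $\Xi$. Let $\Gamma\subset G(K)$ be finitely generated, and write $\bar R$ for the image in $A$ of $R\in\Gamma$. Consider the point of $A^l\times(A^\vee)^r$ whose coordinates are the $\bar R$ and the $q_\chi$, as $R$ and $\chi$ run over generators of $\Gamma$ and $\Xi$. For some $N\ge1$, its $N$-th multiple $b$ generates an abelian variety $B$.

For $R\in N\Gamma$ and $\chi\in N\Xi$ there are unique homomorphisms $\pi_R:B\lra A$ and $\kappa_\chi:B\lra A^\vee$ with $\pi_R(b)=\bar R$ and $\kappa_\chi(b)=q_\chi$. The image $R_\chi$ of $R$ in $G_{q_\chi}$ is a nonzero vector of $\cP_A$ at $(\bar R,q_\chi)$. We obtain a symbol
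\[
\sigma(R,\chi)=\bigl((\pi_R,\kappa_\chi)^*\cP_A,\;R_\chi\bigr).
\]
It is additive in each variable, because $\cP_A$ is a biextension. So these symbols generate a finitely generated group $X$, and we get a bilinear map $\Gamma_\Q\times\Xi_\Q\lra X_\Q$.

\begin{lemma}
\label{lem:ribet}
Suppose that $\pi_R$ is surjective and $\sigma(R,\chi)$ is torsion. Then $\kappa_\chi=\beta\pi_R$ for a unique $\beta\in\Hom(A,A^\vee)_\Q$, and $\beta^\vee=-\beta$. If $\beta=f-f^\vee$ with $f\in\Hom(A,A^\vee)_\Q$, then $R_{M\chi}=r_{Mf}(\bar R)$ for all sufficiently divisible $M$.
\end{lemma}

\begin{proof}
By \eqref{eq:class} we have $\pi_R^\vee\kappa_\chi+\kappa_\chi^\vee\pi_R=0$. Since $\pi_R^\vee$ has finite kernel, $\kappa_\chi$ kills $(\ker\pi_R)^0$. Hence $\kappa_\chi=\beta\pi_R$, and the same equation gives $\beta+\beta^\vee=0$.

For sufficiently divisible $M$, the symbol $\sigma(R,M\chi)$ is the identity. This says that $R_{M\chi}$ is the value at $b$ of the rigidified trivialization of $(\pi_R,M\beta\pi_R)^*\cP_A$. By uniqueness, that trivialization is pulled back from the graph of $M\beta$.
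\end{proof}

\begin{lemma}
\label{lem:special}
A point $R\in\Gamma$ is special if it satisfies one of the following conditions:
\begin{enumerate}
\item[(S1)] $\pi_R=0$, and the map $\sigma(R,\cdot):\Xi_\Q\lra X_\Q$ has rank at most $1$;
\item[(S2)] the image of $\pi_R$ has dimension at most $1$, and this map is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $R\in N\Gamma$. If $\pi_R=0$, then $R$ lies in the torus and $\sigma(R,\chi)=\chi(R)\in K^*$, so the claim is clear.

Otherwise the image of $\pi_R$ is an elliptic curve $E$. Replacing $G$ by the preimage of $E$ does not change the symbols $\sigma(R,\chi)$, so assume that $A=E$. Lemma~\ref{lem:ribet} gives an additive map $\chi\mapsto\beta_\chi$ into the antisymmetric part of $\End(E)_\Q$, which has dimension at most $1$. Its kernel $\Xi_0$ therefore has corank at most $1$.

Each $\chi\in\Xi_0$ has $q_\chi=0$. So it extends to a character of $G$, whose value at $R$ is a root of unity. The identity component $G'$ of the common kernel of these characters contains a nonzero multiple of $R$. If $\Xi_0$ has corank $0$, then $\dim G'=1$. If it has corank $1$, choose $\chi\notin\Xi_0$ with $R_\chi=r_f(\bar R)$. The map $G'\lra G_{q_\chi}$ is an isogeny, and a multiple of its inverse takes $r_f(\bar R)$ to a nonzero multiple of $R$.
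\end{proof}

\subsection{Heights and canonical metrics}
\label{subsec:heights}
Here $k=\Qbar$. Let $F$ be a totally imaginary number field over which all the data are defined, including the points of $C_\infty:=C\setminus U$. We extend each place $v$ of $F$ to $\Qbar$. Conjugates are taken over $F$. Let $h\ge0$ be a Weil height on $C$ of degree $1$, defined over $F$.

A rigidified symmetric line bundle on an abelian variety has a canonical metric at each place. These metrics are compatible with tensor products and with pullback by homomorphisms \cite[\S9.5]{BG}. For a symbol $\sigma=(L,s)$ and $t\in U$, we put
\[
\lambda_{\sigma,v}(t)=-\log\|s_t\|_v .
\]
This is additive in $\sigma$. If $\sigma$ is trivial at $t$ along some $B'$, then $\lambda_{\sigma,v}(t')=0$ for every $v$ and every conjugate $t'$ of $t$.

Let $E$ be an elliptic curve over $K$ and let $v$ be archimedean. On a small disc in $U(\C)$, write $E_t=\C/(\Z+\Z\tau(t))$, and let $z,u$ be holomorphic logarithms of $x,y\in E(K)$. If $s$ is a nowhere vanishing section of $(x,y)^*\cP_E$ on the disc, the usual formula for the norm of a theta function gives
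\begin{equation}
\label{eq:norm}
-\log\|s\|_v=c_0\,\frac{\im z\,\im u}{\im\tau}+(\text{a harmonic function}),
\end{equation}
with an absolute constant $c_0\ne0$. The \emph{Betti form} $\omega_x$ is a fixed positive multiple of $dd^c\bigl((\im z)^2/\im\tau\bigr)$. It is a real analytic semipositive form on $U(\C)$. It is quadratic in $x$, so it also makes sense for points with real coefficients.

Let $V\subset E(K)$ be finitely generated, and fix a norm on $V_\R$. We normalize N\'eron--Tate heights by the divisor $(0)$. Both the geometric height $\hhat_E$ and $\hhat_t(y):=\hhat_{E_t}(y_t)$ are positive semidefinite quadratic forms on $V_\R$. The kernel of $\hhat_E$ is spanned by the constant points of $V$ \cite[Chapter~6]{Lang}. Silverman's estimates \cite{Sil83}, applied to generators of $V$ and their pairwise sums, give
\begin{equation}
\label{eq:variation}
\hhat_t(y)\ll|y|^2(1+h(t)),\qquad \hhat_t(y)=\hhat_E(y)h(t)+o\bigl(|y|^2h(t)\bigr),
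\end{equation}
uniformly in $y\in V_\R$. The second estimate is for $h(t)\to\infty$.

\begin{thm}[{DeMarco--Mavraki \cite[Theorem~1.1 and \S3]{DM}}]
\label{thm:DM}
Let $y\in E(K)$ be nonconstant. Then $t\mapsto\hhat_t(y)$ is the height attached to a $\Q$-line bundle $\overline L_y$ on $C$ of degree $\hhat_E(y)$, with a continuous semipositive adelic metric, and $\overline L_y^2=0$. Its curvature at an archimedean place has no atoms and equals $\omega_y$ on $U(\C)$.
\end{thm}

In particular, the integral of $\omega_y$ is $\hhat_E(y)$ for all $y\in V_\R$. We also use two classical facts.

\begin{thm}[{Zhang \cite[Theorem~1.10]{Zhang}}]
\label{thm:Zhang}
Let $\overline L$ be an ample line bundle on $C$ with a semipositive adelic metric. Every sequence of distinct points $t_j\in C(\Qbar)$ satisfies $\liminf h_{\overline L}(t_j)\ge\overline L^2/(2\deg L)$.
\end{thm}

\begin{thm}[{Roth's theorem on abelian varieties \cite[\S7.3]{Serre}}]
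\label{thm:Roth}
Let $J$ be an abelian variety over $F$, and let $\operatorname{dist}_v$ be the $v$-adic distance in a projective embedding. If $a_j\in J(F)$ and $\hhat(a_j)\to\infty$, then $\log\operatorname{dist}_v(a_j,0)=o(\hhat(a_j))$.
\end{thm}

\subsection{Unlikely intersections}
We quote the following three results.

\begin{thm}[{Barroero--Capuano \cite[Theorem~1.1]{BC20}}]
\label{thm:BC}
Let $k=\Qbar$, and let $b\in B(K)$ generate the abelian variety $B$. Only finitely many $t$ have the property that a nonzero multiple of $b_t$ lies in $B'_t$ for some abelian subvariety $B'\subset B$ of codimension at least $2$.
\end{thm}

\begin{thm}[{Maurin \cite{Maurin}, Bombieri--Masser--Zannier \cite{BMZ}}]
\label{thm:Maurin}
In characteristic $0$, an irreducible curve in $\Gm^r$ which lies in no proper algebraic subgroup has finite intersection with the union of the subgroups of codimension at least $2$.
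\end{thm}

\begin{thm}[{Barroero \cite{Bar}, Barroero--Dill \cite[Theorem~1.2]{BD}}]
\label{thm:CM}
Let $E$ be a non-isotrivial elliptic curve over $K$ and let $p\in E^r(K)$ generate $E^r$. There are only finitely many $t\in C(k)$ such that $E_t$ has complex multiplication and $p_t$ lies in a proper algebraic subgroup of $E_t^r$.
\end{thm}

\subsection{Orders of vanishing}
Let $\cG$ be a smooth separated commutative group scheme over $k[[z]]$. For a nonzero section $\gamma$, let $\ord\gamma$ be the largest $j$ such that $\gamma\equiv0$ modulo $z^j$. The next lemma is a version of \cite[Lemma~4]{Sil04}.

\begin{lemma}
\label{lem:order}
The function $\ord$ is bounded on the nonzero elements of any finitely generated group $\Gamma$ of sections of $\cG$.
\end{lemma}

\begin{proof}
Let $\Gamma_j\subset\Gamma$ be the subgroup of sections which vanish modulo $z^j$. For $j\ge1$, the quotient $\Gamma_j/\Gamma_{j+1}$ embeds in the Lie algebra of the special fiber, so it is torsion-free. Each strict inclusion $\Gamma_{j+1}\subsetneq\Gamma_j$ therefore lowers the rank. Hence $\Gamma_j$ is eventually equal to $\bigcap_j\Gamma_j=0$.
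\end{proof}

\section{Relations in the Poincar\'e bundle}
\label{sec:poincare}

In this section $k=\Qbar$. We fix an elliptic curve $E$ over $K$, a point $b\in E^r(K)$ which generates $E^r$, and a finitely generated group $X\subset\cS(E^r,b)$. Put $V=\Hom(E^r,E)\,b$.

We call $\sigma\in X$ a \emph{relation at $t\in U(\Qbar)$} if the following conditions hold:
\begin{itemize}
\item $\sigma=((\phi,\psi)^*\cP_E,s)$ for some $\phi,\psi\in\Hom(E^r,E)$ with $\phi\ne0$;
\item the point $x=\phi(b)$ has torsion specialization at $t$;
\item $\lambda_{\sigma,v}(t')=0$ for every place $v$ and every conjugate $t'$ of $t$.
\end{itemize}
We write $y=\psi(b)$. The point $x$ is nontorsion but has a torsion specialization, so it is nonconstant.

\begin{thm}
\label{thm:key}
For all but finitely many $t\in U(\Qbar)$, every relation at $t$ is a torsion element of $X$.
\end{thm}

The proof rests on three propositions.

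\begin{prop}
\label{prop:rigid}
Let $\sigma$ be a relation at some point. If $\lambda_{\sigma,v}$ vanishes identically on $U(\C)$ for an archimedean place $v$, then $\sigma$ is torsion.
\end{prop}

\begin{proof}
It is enough to show that the bundle $(\phi,\psi)^*\cP_E$ is torsion. A power of $\sigma$ is then a rational function of absolute value $1$ on $U(\C)$, hence a constant. Since $\sigma$ is a relation, this constant has absolute value $1$ at every place, so it is a root of unity.

{\bf Case 1.} $E$ is not isotrivial.

By \eqref{eq:norm}, on a small disc we have $\im z\,\im u=\im\tau\,\im\ell$ for some holomorphic function $\ell$. This says that the holomorphic map
\[
w=(1,\tau,z,u,\ell,zu-\tau\ell)
\]
takes values in the null cone of the nondegenerate Hermitian form
\[
2\operatorname{Re}\bigl(w_1\overline w_6+w_2\overline w_5-w_3\overline w_4\bigr)
\]
on $\C^6$. The pairing of $w(t_1)$ with $w(t_2)$ is holomorphic in $t_1$, antiholomorphic in $t_2$, and zero for $t_1=t_2$. So it vanishes identically. The values of $w$ thus span a totally isotropic subspace, of dimension at most $3$. It follows that $1,\tau,z,u$ are linearly dependent over $\C$. Since $\tau$ is nonconstant, a nontrivial linear combination of $z$ and $u$ lies in $\C+\C\tau$.

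Analytic continuation of logarithms attaches to $x$ and $y$ classes in the group $H^1(\pi_1(U(\C)),\Lambda)$, where $\Lambda$ is the period lattice. The two basic periods are linearly independent over $\C$ as functions. So the relation just found makes the two classes linearly dependent over $\C$, and hence over $\Q$. A point whose class vanishes has a single-valued logarithm. It is then infinitely divisible in the finitely generated group $E(\C(C))$, so it is zero.

We conclude that $y=\rho x$ in $V_\Q$ for some $\rho\in\Q$. By \eqref{eq:norm} we get $\rho\,\omega_x=0$. As $\omega_x\ne0$, this gives $\rho=0$ and $\psi=0$.

{\bf Case 2.} $E$ is constant.

Now \eqref{eq:norm} shows that the meromorphic function $du/dz$ takes purely imaginary values. So it is an imaginary constant $\alpha$. The periods of the nonconstant map $x:C\lra E$ have finite index in the lattice of $E$, so $\alpha\in\End(E)_\Q$.

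By \eqref{eq:class}, the bundle $(\phi,\alpha\phi)^*\cP_E$ is trivial up to torsion. After passing to a power of $\sigma$, we may therefore replace $\psi$ by $\psi-\alpha\phi$ and assume that $y$ is constant. Then $s$ is a rational section of $x^*(\cP_E|_{E\times\{y\}})$. The metric on this bundle is continuous on all of $C(\C)$, and $s$ has constant norm, so $s$ has no zeros or poles. The map $x^*:\Pic^0(E)\lra\Pic^0(C)$ has finite kernel. Hence $y$ is torsion and $\psi=0$.
\end{proof}

\begin{prop}
\label{prop:height}
The points $t\in U(\Qbar)$ at which there is a nontorsion relation have bounded height.
\end{prop}

\begin{proof}
If $E$ is not isotrivial, then $\hhat_E$ is positive definite on $V_\R$. By \eqref{eq:variation}, so is $\hhat_t$ once $h(t)$ is large, and we are done.

Let $E$ be constant. Suppose that we have a sequence of points $t$, with nontorsion relations $\sigma$, along which $h:=h(t)\to\infty$. Implied constants below do not depend on the term of the sequence. Put $d=[F(t):F]$.

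The curve $C$ has genus $g\ge1$, because it dominates $E$. Enlarging $F$, we embed $C$ in its Jacobian $J$ by means of a rational point. Write
\[
x=x_0+\xi,\qquad y=y_0+\eta,
\]
with $x_0,y_0\in\Hom(J,E)$ and $\xi,\eta\in E(F)$. For $w\in\Hom(J,E)_\Q$, let $w^*$ be its adjoint for the principal polarizations. Define $|w|\ge0$ by $ww^*=|w|^2$, so that $|w|^2=\hhat_E(w)$ is the degree of $w$ on $C$.

On both $J$ and $E$, let $\langle\cdot,\cdot\rangle$ be the N\'eron--Tate pairing, with $\|a\|^2=\langle a,a\rangle$ equal to twice the height for the principal polarization. Then $\|w(a)\|\le|w|\,\|a\|$. The point $x_0(t')+\xi$ is torsion for every conjugate $t'$ of $t$. So \eqref{eq:variation} gives
\begin{equation}
\label{eq:xi}
\|\xi\|^2=(2+o(1))\,|x_0|^2h,\qquad
\Bigl\|\sum_{t'}t'\Bigr\|^2\ge\frac{d^2\|\xi\|^2}{|x_0|^2}=(2+o(1))\,d^2h .
\end{equation}

{\bf Step 1.} \emph{The divisor of $s$ controls its norm.}

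For any $(L,s)\in X$, the bundle $L$ is defined over $\Qbar$. So $s$ is a rational section of the line bundle $b^*L$ on the projective curve $C$, with some divisor $\sum_{c\in C_\infty}n_c\,(c)$. Put $\mu=\max|n_c|$. Extend $b$ to a morphism $\tilde b:J\lra E^r$, and let $\nu\in\NS(J)$ be the class of $\tilde b^*L$. Fix nonnegative local heights $\lambda_{c,v}$ for the points $c\in C_\infty$. Then
\begin{equation}
\label{eq:local}
\lambda_{\sigma,v}=\sum_{c}n_c\lambda_{c,v}+g_{\sigma,v},
\end{equation}
where $g_{\sigma,v}$ is a bounded function which is additive in $\sigma$.

Since $X$ is finitely generated, there is a finite set $S$ of places, containing the archimedean ones, such that $g_{\sigma,v}=0$ for all $\sigma\in X$ and $v\notin S$. We take $S$ so large that, for $v\notin S$, at most one of the $\lambda_{c,v}$ is nonzero at any given point. For $v\in S$, at most one of them exceeds a fixed constant at any given point.

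Suppose that $\mu=0$ and $\nu=0$. Then $\tilde b^*L$ lies in $\Pic^0(J)$ and is trivial on $C$, so it is trivial. N\'eron functions are compatible, up to additive constants, with translations and homomorphisms \cite[Chapter~11, Theorem~1.1]{Lang}. So $g_{\sigma,v}=\lambda_{\sigma,v}$ is constant in this case. Therefore $g_{\sigma,v}$, modulo constants, is a linear function of $((n_c)_c,\nu)$. For $v\in S$ we obtain
\begin{equation}
\label{eq:osc}
\sup g_{\sigma,v}-\inf g_{\sigma,v}\ll\mu+|\nu| .
\end{equation}

We claim that our relations satisfy $|\nu|\ll\mu$ once $h$ is large. Write $y_0=\theta x_0+w$ with $\theta\in\End(E)_\Q$ and $wx_0^*=0$. Subtracting an imaginary multiple of $\phi$ from $\psi$ does not change $L$ in $\Pic(E^r)_\Q$. So we may assume that $\theta\in\Q$. Taking degrees on $C$ gives $2\theta|x_0|^2=\pm\sum n_c$. Since $\nu=\pm(2\theta x_0^*x_0+x_0^*w+w^*x_0)$, we get
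\begin{equation}
\label{eq:nu}
|\nu|\ll\mu+|x_0|\,|w| .
\end{equation}

Next, $\tilde b^*L$ is the product of $(x_0,y_0)^*\cP_E$ and of the pullbacks, by $x_0$ and $y_0$, of the bundles in $\Pic^0(E)$ attached to $\eta$ and $\xi$. The first factor is symmetric with class $\nu$. Restricting to $C$, we find in $J(\Qbar)_\Q$ that
\[
\sum_c n_c\,c=\epsilon(\nu)\pm(x_0^*\eta+y_0^*\xi),
\]
where $\epsilon$ is a fixed linear map on $\NS(J)_\Q$. Hence $\|x_0^*\eta+y_0^*\xi\|\ll\mu+|\nu|$. But $w(x_0^*\eta+y_0^*\xi)=|w|^2\xi$. Together with \eqref{eq:nu}, this yields
\[
|w|\,\|\xi\|\ll\mu+|x_0|\,|w| .
\]
By \eqref{eq:xi} we have $\|\xi\|/|x_0|\to\infty$. So $|x_0|\,|w|\ll\mu$, and \eqref{eq:nu} proves the claim.

In particular $\mu\ne0$. Otherwise $\nu=0$, so that $\lambda_{\sigma,v}$ would be constant and hence zero, and Proposition~\ref{prop:rigid} would make $\sigma$ torsion.

{\bf Step 2.} \emph{At one place, all conjugates of $t$ are close to $C_\infty$.}

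Choose $c_1$ with $|n_{c_1}|=\mu$. For $v\notin S$, equation \eqref{eq:local} shows that $\lambda_{c_1,v}$ vanishes at every conjugate of $t$. The height of $t$ relative to $(c_1)$ is $(1+o(1))h$. So, after passing to a subsequence, there are a fixed place $v\in S$ and a fixed $\delta>0$ such that $\lambda_{c_1,v}(t_1)\ge\delta h$ for some conjugate $t_1$.

By \eqref{eq:local}, we have $|g_{\sigma,v}(t_1)|\ge\mu(\delta h-O(1))$. By \eqref{eq:osc} and the claim, the same bound holds at every conjugate $t'$. Using \eqref{eq:local} again, we find for each $t'$ a point $c(t')\in C_\infty$ with
\begin{equation}
\label{eq:close}
\lambda_{c(t'),v}(t')\ge\delta h-O(1).
\end{equation}

{\bf Step 3.} \emph{The degree $d$ is bounded.}

Let $h_\Delta$ be the height on $C\times C$ given by nonnegative local heights $\lambda_{\Delta,v}$ for the diagonal. For conjugates $t',t''$ of $t$, Mumford's formula \cite{Mum} (see \cite[\S9.4]{BG}) reads
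\[
h_\Delta(t',t'')=2h-\langle t',t''\rangle+o(h),\qquad \|t'\|^2=2gh+o(h).
\]
Summing and using \eqref{eq:xi}, we get
\begin{equation}
\label{eq:mumford}
\sum_{t'\ne t''}h_\Delta(t',t'')\le2gdh+o(d^2h).
\end{equation}

The set of pairs in this sum is Galois stable. So the sum is at least a fixed positive multiple of $\sum_{t'\ne t''}\lambda_{\Delta,v}(t',t'')$. At least $d/\#C_\infty$ conjugates share the same point $c(t')$. By \eqref{eq:close}, any two of them satisfy $\lambda_{\Delta,v}(t',t'')\ge\delta h-O(1)$. If $d$ were unbounded, the left side of \eqref{eq:mumford} would be $\gg d^2h$ along a subsequence, which is impossible.

{\bf Step 4.} \emph{Conclusion.}

Put $a=\sum_{t'}(t'-c(t'))\in J(F)$. Since $d$ is bounded, \eqref{eq:close} gives $-\log\operatorname{dist}_v(a,0)\gg h$. We also have $\|a\|^2\ll h$, while $\|a\|^2\gg h$ by \eqref{eq:xi}. This contradicts Theorem~\ref{thm:Roth}.
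\end{proof}

\begin{prop}
\label{prop:dense}
Let $t_j\in U(\Qbar)$ be distinct points of bounded height, and let $x_j\in V$ be nonzero points such that $(x_j)_{t_j}$ is torsion. Fix an archimedean place $v$. After passing to a subsequence, every nonempty open subset of $U(\C)$ contains a conjugate of $t_j$ for all large $j$.
\end{prop}

\begin{proof}
Pass to a subsequence along which $x_j/|x_j|$ tends to some $x\in V_\R$. Since $\hhat_{t_j}(x_j)=0$, the first estimate in \eqref{eq:variation} gives
\begin{equation}
\label{eq:small}
\limsup_{j\to\infty}\hhat_{t_j}(y)\ll|y-x|^2\qquad\text{for all }y\in V_\R .
\end{equation}
On the span of the constant points, $\hhat_t$ is positive definite and independent of $t$. Taking $y=x$, we see that $x$ is not in this span. So $\hhat_E(x)>0$ and $\omega_x\ne0$. Being real analytic, $\omega_x$ is strictly positive on a dense open set.

Suppose that infinitely many $t_j$ have no conjugate in a nonempty open set $\Omega$. Choose a smooth function $f\ge0$, not identically zero, with compact support in $\Omega\cap\{\omega_x>0\}$. Fix $\varepsilon>0$ so small that $\omega_x+\varepsilon\,dd^cf$ is strictly positive on the support of $f$, and so small that
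\[
I(x)>0,\qquad\text{where } I(y):=2\varepsilon\int f\,\omega_y+\varepsilon^2\int f\,dd^cf .
\]

Let $y\in V_\Q$ be close to $x$, and multiply the metric of $\overline L_y$ at $v$ by $e^{-\varepsilon f}$. By Theorem~\ref{thm:DM}, the new metric is semipositive, and its self-intersection is a fixed positive multiple of $I(y)$. The height of each of our points $t_j$ is unchanged. Theorem~\ref{thm:Zhang} and \eqref{eq:small} now give $I(y)\ll|y-x|^2$. Letting $y$ tend to $x$, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Suppose that there are nontorsion relations $\sigma_j$ at distinct points $t_j$. By Proposition~\ref{prop:height} the $t_j$ have bounded height, so we may assume the conclusion of Proposition~\ref{prop:dense} for some archimedean place $v$.

The functions $\lambda_{\sigma_j,v}$ lie in a finite-dimensional space of continuous functions on $U(\C)$. They are nonzero by Proposition~\ref{prop:rigid}. After rescaling and passing to a subsequence, they converge locally uniformly to a nonzero function. Hence there is a nonempty open set on which $\lambda_{\sigma_j,v}$ has no zero for large $j$. But $\lambda_{\sigma_j,v}$ vanishes at every conjugate of $t_j$, and for large $j$ one of these conjugates lies in that set.
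\end{proof}

\section{Proof of the main results}
\label{sec:proof}

We return to an arbitrary algebraically closed field $k$ of characteristic $0$. All three theorems follow from the next proposition.

\begin{prop}
\label{prop:relations}
Let $b\in B(K)$ generate the abelian variety $B$, and let $X\subset\cS(B,b)$ be finitely generated. For all but finitely many $t\in U(k)$, the following statements hold.
\begin{enumerate}
\item[(a)] If $B'\subset B$ is an abelian subvariety and $B'_t$ contains a nonzero multiple of $b_t$, then $B'$ has codimension at most $1$.
\item[(b)] The elements of $X\cap K^*$ whose value at $t$ is a root of unity form a group of rank at most $1$.
\item[(c)] If $\sigma\in X$ is trivial at $t$ along an abelian subvariety of codimension $1$, then $\sigma$ is torsion.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (b) is Theorem~\ref{thm:Maurin}, applied to a basis of $X\cap K^*$ modulo torsion; it is trivial if these functions are all constant. Call $t$ \emph{bad} if (a) or (c) fails.

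{\bf Step 1.} \emph{The case $k=\Qbar$.}

Statement (a) is Theorem~\ref{thm:BC}. For (c), let $\sigma=(L,s)$ be trivial at $t$ along a subvariety $B'$ of codimension $1$. The quotient $B/B'$ lies in one of finitely many isogeny classes, so we may assume that it is isogenous to a fixed curve $E$. Let $\rho:B\lra E^r$ be the surjection given by a basis of $\Hom(B,E)_\Q$ over $\End(E)_\Q$.

The variety $B$ is isogenous to $B'\times E$, and
\[
\NS(B'\times E)=\NS(B')\oplus\Hom(B',E)\oplus\NS(E).
\]
Since $L|_{B'}$ is trivial, a power of $L$ has the form $\rho^*(\phi,\psi)^*\cP_E$ with $B'=(\ker\phi\rho)^0$. The pullback map $\cS(E^r,\rho(b))\lra\cS(B,b)$ has finite kernel, so the preimage $X'$ of $X$ is finitely generated. A power of $\sigma$ is then the pullback of an element of $X'$ which is a relation at $t$ in the sense of Section~\ref{sec:poincare}. Theorem~\ref{thm:key} gives (c).

{\bf Step 2.} \emph{Spreading out.}

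Now let $k$ be arbitrary, and suppose that there are infinitely many bad points $t_j$. The data are defined over a finitely generated extension $k_1$ of $\Qbar$. For each $j$ there is a nonzero $e_j\in\End(B)$ such that $\gamma_j:=e_j(b)$ vanishes at $t_j$. So the $t_j$ are algebraic over $k_1$, and by Step~1 we may assume that $k_1\ne\Qbar$.

Let $W$ be a normal projective variety over $\Qbar$ with function field $k_1(C)$, and fix a projective embedding of $W$. Choose a smooth dense open set $W_0\subset W$ over which $B$ extends to an abelian scheme and $b$ and the symbols in $X$ spread out. After passing to a subsequence, the $t_j$ define distinct prime divisors $Z_j\subset W$ which meet $W_0$.

Take the N\'eron model of $B$ at the generic point of each of the finitely many prime divisors in $W\setminus W_0$. Spreading these models out and gluing, we obtain a smooth open set $W_1\supset W_0$, with complement of codimension at least $2$, and a smooth separated group scheme $\cB\lra W_1$ extending $B$. We may assume that every point of the finitely generated group $\End(B)\,b$ extends to a section of $\cB$. The section $\gamma_j$ vanishes on $Z_j\cap W_1$.

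{\bf Step 3.} \emph{Restriction to a curve.}

Let $Y\subset W$ be a general linear curve section defined over $\Qbar$, and put $Y_0=Y\cap W_0$. Then $Y$ is smooth and irreducible, and it lies in $W_1$. By the Lefschetz theorem \cite[Part~II, \S5.1]{GM}, the map $\pi_1(Y_0(\C))\lra\pi_1(W_0(\C))$ is surjective. We claim that $b|_Y$ generates $B|_Y$, and that nontorsion elements of $X$ stay nontorsion on $Y$.

Since the $3$-torsion is rational, every geometric endomorphism of $B|_Y$ is defined over $\Qbar(Y)$ \cite{Silverberg}. Its action on homology commutes with $\pi_1(Y_0(\C))$, hence with $\pi_1(W_0(\C))$. A flat endomorphism of the homology which comes from an endomorphism of one fiber comes from an endomorphism of the abelian scheme \cite[(4.1.3.2)]{Deligne}. So $\End(B|_Y)=\End(B)$.

Next, suppose that a section $\gamma$ of $\cB$ vanishes on $Y_0$. For every $M$, the \'etale cover $[M]^{-1}\gamma$ of $W_0$ has a section over $Y_0$, and therefore over $W_0$. So $\gamma$ is infinitely divisible. By the Lang--N\'eron theorem, a nonzero multiple of $\gamma$ is a constant section of the trace of $B$. Since $\gamma$ vanishes somewhere, it is torsion. It follows that no nonzero endomorphism kills $b|_Y$, which is the first claim.

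The same argument with $M$-th roots shows that a unit on $W_0$ which equals $1$ on $Y_0$ is equal to $1$. Also, a symmetric bundle on $B$ whose restriction to $B|_Y$ is torsion has trivial N\'eron--Severi class, so it is torsion. These two facts give the second claim.

The conditions which make $t_j$ bad are closed, so they hold at every point of $Z_j\cap W_0$. By the claims, every point of $Z_j\cap Y_0$ is bad for the data restricted to $Y$. Step~1 now provides a finite set $\Phi_Y\subset Y$, containing $Y\setminus Y_0$, such that
\begin{equation}
\label{eq:finite}
Z_j\cap Y\subset\Phi_Y\qquad\text{for all }j.
\end{equation}

{\bf Step 4.} \emph{Conclusion.}

Let $c\in\Phi_Y$. The section $\gamma_j$ vanishes on $Z_j\cap W_1$, and $\gamma_j|_Y\ne0$. So the intersection multiplicity of $Z_j$ and $Y$ at $c$ is at most $\ord_c(\gamma_j|_Y)$. By Lemma~\ref{lem:order}, this is bounded independently of $j$. Hence $\deg Z_j=Z_j\cdot Y$ is bounded.

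Infinitely many $Z_j$ therefore lie in one Chow variety. Choose a minimal closed subset $\mathcal H$ of it containing infinitely many $Z_j$, and discard the other $Z_j$. Passing through a given point of $W$ is a closed condition on $\mathcal H$. By minimality, each point of $W$ lies either on all the $Z_j$ or on only finitely many of them.

The set $\bigcap_jZ_j$ has codimension at least $2$, so we may repeat Step~3 with a curve $Y$ which avoids it. Then only finitely many $Z_j$ meet $\Phi_Y$. But every $Z_j$ meets the linear section $Y$, and this contradicts \eqref{eq:finite}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ML}]
Form $N$, $B$, $b$ and $X$ as in \S\ref{subsec:sections}, and let $t$ satisfy the conclusions of Proposition~\ref{prop:relations}. Let $R\in\Gamma$ with $R_t$ torsion. By Lemma~\ref{lem:special}, it suffices to show that $R$ satisfies (S1) or (S2). Passing to a multiple, we assume that $R\in N\Gamma$ and $R_t=0$.

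The fiber at $t$ of $B'=(\ker\pi_R)^0$ contains a nonzero multiple of $b_t$. By (a), the image of $\pi_R$ has dimension at most $1$. If $\pi_R=0$, the functions $\chi(R)\in X\cap K^*$ equal $1$ at $t$, and (b) gives (S1).

Otherwise $B'$ has codimension $1$. For each $\chi\in N\Xi$, the bundle of $\sigma(R,\chi)$ is trivialized on $B'$ by the trivialization of $\cP_A$ on $\{0\}\times A^\vee$. The origin $(R_\chi)_t$ of $(G_{q_\chi})_t$ is a value of this trivialization. So $\sigma(R,\chi)$ is trivial at $t$ along $B'$, and (c) gives (S2).

The last assertion of the theorem follows by applying the first one to $\Gamma+\Z Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G=G_1\times\dots\times G_n$, and let $\Gamma\subset G(K)$ be generated by all the $P_i$ and $Q_i$. Suppose that (ii) fails. Then there is a sequence of distinct points $t\in\Sigma$ with $[m_{i,t}]P_i\ne Q_i$ for all $i$. A nonzero section has only finitely many zeros, so $|m_{i,t}|\to\infty$ for each $i$. Put
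\[
R^{(t)}=\sum_{i=1}^n\Bigl(P_i-\frac1{m_{i,t}}Q_i\Bigr)\in\Gamma_\Q .
\]
A nonzero multiple of $R^{(t)}$ is represented by a point of $\Gamma$ which vanishes at $t$. By the preceding proof, all but finitely many $R^{(t)}$ satisfy (S1) or (S2).

Each of these conditions bounds the ranks of linear maps which depend linearly on $R$. These maps are $\sigma(R,\cdot)$ and the map induced by $\pi_R$ on rational homology, computed for a complex embedding of a finitely generated field of definition. So both conditions are closed for the real topology on $\Gamma_\Q$. As $R^{(t)}$ tends to $(P_1,\dots,P_n)$, this point satisfies (S1) or (S2). It is special by Lemma~\ref{lem:special}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pink}]
We begin with a remark. For an abelian subvariety $A'\subset A$, put $A''=(A/A')^\vee\subset A^\vee$. The bundle $\cP_A$ has a unique rigidified trivialization on $A'\times A''$, and this trivialization is biadditive. The extension $G_q$ splits over $A'$ exactly when $q\in A''$. The splitting is then unique, and it is given by the trivialization. The same holds in each fiber.

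Assume (ii), and put $A'=(\ker\phi)^0$ and $\beta=f-f^\vee$. Then $\beta(A')\subset A''$. A nonconstant point of an elliptic curve has infinitely many torsion specializations \cite[Chapter~3]{Zannier}. So for infinitely many $t$ we have $Mp_t\in A'_t$ for some $M\ge1$.

For such $t$, the image of $MP_t$ in the pushout by $M\chi$ is $r_f(Mp_t)$. On the graph of $\beta|_{A'}$, the trivialization defining $r_f$ agrees with the one on $A'\times A''$, by uniqueness. So $r_f(Mp_t)$ lies in the splitting over $A'_t$. The preimage $H\subset G_t$ of this splitting has codimension $2$. The subgroup $[M]^{-1}H$ is admissible and contains $P_t$. This proves (i).

Conversely, assume (i). Under the biextension isomorphisms we have $r_f(Np)=r_{N^2f}(p)$, so it suffices to prove (ii) for a multiple of $P$. We may therefore use \S\ref{subsec:sections} with $\pi=\pi_P$ a homomorphism; it is surjective.

Choose $t$ satisfying the conclusions of Proposition~\ref{prop:relations}, together with a connected admissible subgroup $H\subset G_t$ of codimension at least $2$ which contains some $MP_t$, $M\ge1$. Let $A'_t$ be the image of $H$. Let $\Xi_H$ be the group of characters in $N\Xi$ which are trivial on $T_t\cap H$. Then
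\begin{equation}
\label{eq:codim}
\operatorname{rank}\Xi_H+\operatorname{codim}A'\ge2 .
\end{equation}
For $\chi\in\Xi_H$, the image of $H$ in $(G_{q_\chi})_t$ is a splitting over $A'_t$. By the remark, $(q_\chi)_t\in A''_t$, and $M(P_\chi)_t$ is a value of the trivialization on $A'_t\times A''_t$.

Let $B'$ be the largest abelian subvariety of $B$ such that $\pi(B')\subset A'$ and $\kappa_\chi(B')\subset A''$ for all $\chi\in\Xi_H$. Then $B'_t$ contains a nonzero multiple of $b_t$, and $\sigma(P,\chi)$ is trivial at $t$ along $B'$ for every $\chi\in\Xi_H$. By (a), $B'$ has codimension at most $1$. Since $P$ generates $G$, we also know:
\begin{equation}
\label{eq:generic}
\text{if $\chi\ne0$ and $\kappa_\chi=0$, then $P_\chi\in K^*$ is not a root of unity.}
\end{equation}

If $B'=B$, then $A'=A$ and $\kappa_\chi=0$ for all $\chi\in\Xi_H$. In that case \eqref{eq:codim} and \eqref{eq:generic} contradict (b). So $B'$ has codimension $1$, and (c) shows that $\sigma(P,\chi)$ is torsion for all $\chi\in\Xi_H$. By Lemma~\ref{lem:ribet}, we have $\kappa_\chi=\beta_\chi\pi$ with $\beta_\chi$ antisymmetric. The map $\chi\mapsto\beta_\chi$ is injective by \eqref{eq:generic}.

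Suppose that $A'=A$. Then every $\beta_\chi$ kills $\pi(B')$, which has codimension at most $1$. An antisymmetric homomorphism with this property comes from one on $A/\pi(B')$, so the $\beta_\chi$ span a space of dimension at most $1$. This contradicts \eqref{eq:codim}.

Hence $A'=\pi(B')$ has codimension $1$. Choose a nonzero $\chi\in\Xi_H$ and put $\beta=\beta_\chi$, so that $\beta(A')\subset A''$. Let $\phi:A\lra E=A/A'$ be the projection, and choose $e\in\Hom(E,A)_\Q$ with $\phi e=1$. Then $(1-e\phi)^\vee\beta(1-e\phi)=0$. Expanding this identity gives
\[
\beta=\phi^\vee\psi-\psi^\vee\phi,\qquad\text{where }\psi=e^\vee\beta\bigl(1-\tfrac12e\phi\bigr).
\]
By Lemma~\ref{lem:ribet}, after multiplying $\chi$ and $\psi$ by a suitable integer we have $P_\chi=r_f(p)$ with $f=\phi^\vee\psi$. The point $\phi(p)$ is nontorsion but is torsion at $t$, so it is nonconstant. This proves (ii).

Finally, if $A$ is isotrivial, every subgroup of $G_t$ is admissible. If $A$ is isogenous to a power of a non-isotrivial curve $E$, a non-admissible subgroup can only occur when $E_t$ has complex multiplication, and its image in $A_t$ is a proper subgroup. By Theorem~\ref{thm:CM}, such a subgroup contains $P_t$ for only finitely many $t$.
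\end{proof}

\section{Common divisors of semiabelian sequences}
\label{sec:gcd}

We finish with the application which motivated \cite{GHT}. Let $\cG\lra C$ be a smooth separated commutative group scheme with semiabelian generic fiber. For a nonzero section $R$, the pullback of the zero section is the effective divisor
\[
D_R=\sum_{c\in C(k)}\ord_c(R)\,(c).
\]
When $\cG$ is the N\'eron model of an elliptic curve, this is the divisor used in \cite{Sil04,GHT}. The $\GCD$ of finitely many effective divisors is their coefficientwise minimum.

\begin{prop}
\label{prop:gcd}
Let $\cG_1,\dots,\cG_n$ be such group schemes, and let $P_i,Q_i$ be sections of $\cG_i$. Assume that $(P_1,\dots,P_n)$ is not special. Then there is an effective divisor $D$ on $C$ such that
\[
\GCD\bigl(D_{[m_1]P_1-Q_1},\dots,D_{[m_n]P_n-Q_n}\bigr)\le D
\]
for all integers $m_1,\dots,m_n$ with $[m_i]P_i\ne Q_i$ for every $i$.
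\end{prop}

\begin{proof}
By Theorem~\ref{main}, the supports of all these divisors lie in one finite set. At each point of that set the multiplicities are bounded by Lemma~\ref{lem:order}, applied to the group generated by $P_1$ and $Q_1$.
\end{proof}

For two elliptic curves, this extends \cite[Proposition~4.3(i)]{GHT} from $\Qbar$ to every algebraically closed field of characteristic $0$, a case left open there. For $n=1$, it removes the splitting hypothesis from the corresponding bound in \cite{BCT}. As observed in \cite{BCT}, Ribet sections have to be excluded: if $P=r_f(p)$ with $p$ nonconstant, the supports of the divisors $D_{[m]P}$ have infinite union.

\end{document}
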